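\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ddc}{dd^c}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}

\title{A YTD theorem for constant scalar curvature metrics of Poincar\'e type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a smooth connected divisor in a polarized manifold $(X,L)$. We prove that $X\setminus D$ carries a complete constant scalar curvature K\"ahler metric of Poincar\'e type in $c_1(L)$ whenever the pair $(X,D)$ and the divisor $D$ are uniformly K-stable. This is the existence part of a conjecture of Sz\'ekelyhidi, as amended by Apostolov--Auvray--Sektnan, in its uniform version without automorphisms. No symmetry or smallness is assumed. The metric is a limit of cone metrics whose angle tends to zero, and the main point is a $C^0$ estimate along the forming cusp. It combines an averaged Schwarz lemma, which needs only the scalar curvature, with the $K^\beta$ energy of Darvas--Zhang on the divisor.
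\end{abstract}

\tableofcontents

\section{The main results}

For compact polarized manifolds, the Yau--Tian--Donaldson (YTD) problem has recently been settled. Chen--Cheng \cite{CC1,CC2} reduced the existence of a constant scalar curvature K\"ahler (cscK) metric to properness of the K energy. Boucksom--Jonsson \cite{BJ} and Darvas--Zhang \cite{DZ} characterized properness algebraically. Trusiani \cite{Tru} then showed that uniform K-stability is the right condition, and Liu \cite{Liu} showed that uniformity cannot be dropped.

This paper treats complete metrics on the complement of a divisor. In Donaldson's conjectural picture \cite[\S7]{Don}, such metrics live on the pieces into which a manifold breaks when stability fails.

\paragraph{Poincar\'e type metrics and stability.}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\ge2$, let $\alpha=[\omega]$, and let $D=\{s=0\}$ be a smooth connected divisor. Put $t=-\log|s|^2$, for a Hermitian metric with $|s|$ small. A K\"ahler metric $\omega+\ddc u$ on $X\setminus D$ is of \emph{Poincar\'e type} in $\alpha$ if it is uniformly equivalent to $\omega-\ddc\log t$, $u=O(\log t)$, and all derivatives of $u$ of positive order are bounded in this metric \cite{Auv}. Such a metric is complete, has finite volume, and has a hyperbolic cusp transversal to $D$. We write $V=\alpha^n$, $V_D=D\cdot\alpha^{n-1}$ and
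\[
\bar S=-\frac{n(K_X+D)\cdot\alpha^{n-1}}{V},\qquad
\bar S_D=-\frac{(n-1)K_D\cdot\alpha|_D^{n-2}}{V_D},\qquad \kappa=\bar S_D-\bar S .
\]

Sz\'ekelyhidi \cite{Sze} conjectured that the existence of an extremal metric of this kind is governed by K-stability of the pair $(X,D)$. Auvray proved that a Poincar\'e type cscK metric forces $\kappa>0$ \cite{Auv13}, and forces $D$ to be cscK \cite{Auv}. Apostolov--Auvray--Sektnan \cite{AAS} accordingly added the stability of $D$ to the conjecture. Existence has been known in the K\"ahler--Einstein case \cite{Kob,TY}, for explicit families with large symmetry \cite{Sze,AAS}, and by perturbation of known solutions \cite{Sek}.

When $\alpha=c_1(L)$, the pair $(X,D;L)$ is \emph{uniformly K-stable} if, for some $\delta>0$, its non-Archimedean log K energy satisfies $M^{\NA}_{D}\ge\delta J^{\NA}$ on all normal ample test configurations \cite[\S\S7--8]{BHJ17}. Here $D$ has coefficient one. Our main result is the following.

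\begin{theorem}\label{thm:main}
Let $(X,L)$ be a polarized manifold and $D\subset X$ a smooth connected divisor. If $(X,D;L)$ and $(D,L|_D)$ are uniformly K-stable, then $X\setminus D$ carries a cscK metric of Poincar\'e type in $c_1(L)$.
\end{theorem}

Together with Auvray's theorem and \cite{BDL20,BHJ19}, this gives an equivalence.

\begin{corollary}
Suppose that $(X,D;L)$ is uniformly K-stable and that $\operatorname{Aut}(D,L|_D)$ is finite modulo scalars. The following are equivalent.\smallskip

\noindent(i) $X\setminus D$ carries a cscK metric of Poincar\'e type in $c_1(L)$.\smallskip

\noindent(ii) $D$ carries a cscK metric in $c_1(L|_D)$.\smallskip

\noindent(iii) $(D,L|_D)$ is uniformly K-stable.
\end{corollary}

The hypotheses can be checked in concrete cases. For instance, let $n=2$ and suppose that $K_X+D$ and $-\bar SL-(K_X+D)$ are ample. The J-equation for $K_X+D$ is then solvable \cite{Chen}, so the energy part of $M_D^{\NA}$ dominates a positive multiple of $J^{\NA}$ \cite{CS}. The entropy part is nonnegative, and $D$ has genus at least two. Hence Theorem \ref{thm:main} applies.

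\paragraph{The analytic statement.}
Let $K_\e$ be the K energy of the pair $(X,(1-\e)D)$, whose critical points have cone angle $2\pi\e$ along $D$; see \eqref{eq:Keps}. The next result holds in every K\"ahler class.

\begin{theorem}\label{thm:analytic}
Assume the following.\smallskip

\noindent(i) There is $\delta>0$ such that $K_\e\ge\delta J-C_\e$ for every small $\e>0$.\smallskip

\noindent(ii) The K energy of $(D,\alpha|_D)$ is proper.\smallskip

\noindent(iii) $\kappa>0$.\smallskip

\noindent Then $X\setminus D$ carries a Poincar\'e type cscK metric $\omega-\frac2\kappa\ddc\log t+\ddc\varphi$, with $\varphi$ bounded.
\end{theorem}

No control of the constants $C_\e$ is required. Given this result, Theorem \ref{thm:main} is proved as follows.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lower the coefficient of $D$ from $1$ to $1-\e$. The entropy part of $M^{\NA}$ does not decrease, and the energy part changes by at most $C\e J^{\NA}$. Thus $M^{\NA}_{(1-\e)D}\ge(\delta-C\e)J^{\NA}$, and Proposition \ref{prop:proper} gives (i). The same proposition, applied to $(D,L|_D)$ with no boundary, gives (ii).

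For (iii), take the deformation to the normal cone of $D$ with small parameter $x$, and put $\alpha_y=\alpha-yD$. Its entropy vanishes, as $D$ has log discrepancy zero. Therefore
\[
VM_D^{\NA}=\int_0^x\big(n(K_X+D)\cdot(\alpha_y^{n-1}-\alpha^{n-1})+\bar S(\alpha_y^n-\alpha^n)\big)dy
=\tfrac12nV_D\kappa x^2+O(x^3),
\]
while $VJ^{\NA}=\int_0^x(\alpha^n-\alpha_y^n)dy=\frac12nV_Dx^2+O(x^3)$. Hence $\kappa\ge\delta$, and Theorem \ref{thm:analytic} applies.
\end{proof}

\paragraph{The estimate along the cusp.}
By (i) there are cscK cone metrics of small angle. Properness says little about them near $D$, because the region $\{t\ge T\}$ has volume of order $1/T$.

To see what takes its place, suppose that a neighborhood of $D$ is a product. Write the potential as $-\frac2\kappa\log t+\sigma_t$, where $\sigma_t$ is a potential on $D$. Testing the cscK equation against $\min(t,T)$ gives an identity of the form
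\[
(\text{K energy of }\sigma_T)+(\text{a term measuring the width of the cusp})=\kappa I(\sigma_T)+O(1),
\]
where $I$ is the Monge--Amp\`ere energy. An Ahlfors--Schwarz lemma in the normal direction would bound the second term from below and $I(\sigma_T)$ from above. Properness on $D$ would then bound $\sigma_T$.

We have no Ricci bound with which to prove such a lemma. However, the normal Ricci curvature is the scalar curvature minus the tangential Ricci curvature, and the integral of the latter over a slice is topological. This gives a Schwarz lemma on average (\S\ref{sec:schwarz}).

In general there are no holomorphic slices, and we use the level sets of the Green function of $D$ instead. Potentials on $D$ can then be produced only up to bounded error. This is why we use the $K^\beta$ energy of \cite{DZ}, which, unlike the K energy, is continuous in the potential (\S\ref{sec:slices}).

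\paragraph{Earlier ideas, and what is not proved.}
The use of auxiliary Monge--Amp\`ere equations follows Chen--Cheng \cite{CC1} and Guo--Phong--Tong \cite{GPT}. The Aubin--Yau deformations of \S\ref{sec:AY} are a variant of those in \cite{Ber,DZ}. Cusps were obtained as limits of cones by Guenancia \cite{Gue} in the K\"ahler--Einstein case. Integral identities along the cusp appear in Auvray's study of metrics already known to be of Poincar\'e type \cite{Auv13,Auv}.

We do not treat extremal metrics, divisors with Hamiltonian holomorphic vector fields, or normal crossing divisors. Nor do we prove that \emph{uniform} stability of the pair is necessary. In that direction, Aoi \cite{Aoi} obtains semistability in the absence of holomorphic vector fields.

\section{Preliminaries}

We use $\ddc=\frac i{2\pi}\partial\bar\partial$, $\omega_U=\omega+\ddc U$, $\Delta_U=\tr_{\omega_U}\ddc$, and $|\partial f|_U^2=\tr_{\omega_U}(df\wedge d^cf)$. Integrals are over $X$ unless indicated.

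\paragraph{Energy functionals.}
Let $\cE^1$ be the space of finite energy potentials, and let $\chi$ be a smooth closed $(1,1)$-form with $\bar\chi=n[\chi]\cdot\alpha^{n-1}/V$. Put $\Sigma_k(U)=\sum_{j=0}^k\omega^j\wedge\omega_U^{k-j}$ and
\begin{gather*}
I(U)=\frac1{(n+1)V}\int U\,\Sigma_n(U),\qquad J(U)=\frac1V\int U\omega^n-I(U),\\
\cJ_\chi(U)=\frac1V\int U\chi\wedge\Sigma_{n-1}(U)-\bar\chi I(U),\qquad
\cI(U,U')=\int(U-U')(\omega_{U'}^n-\omega_U^n).
\end{gather*}
If $\sup U=0$, we also put $E(U)=\int(-U)\omega_U^n$. The quantities $1+E(U)$, $1+J(U)$ and $1+\cI(U,0)$ are comparable, and they dominate all mixed energies of $U$. By \cite[Appendix A]{BBJ}, there is $c=c(n)>0$ such that
\begin{equation}\label{eq:holder}
\Big|\int(U_1-U_2)(\omega_{U_3}^n-\omega_{U_4}^n)\Big|\le C\,\cI(U_1,U_2)^c\,\cI(U_3,U_4)^c\max_j\cI(U_j,0)^{1-2c}.
\end{equation}
Mixed products are linear combinations of Monge--Amp\`ere measures of convex combinations of potentials. So \eqref{eq:holder} gives similar H\"older estimates for $J$ and $\cJ_\chi$.

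The same notation is used on $D$, with background form $\omega_D=\omega|_D$. For a K\"ahler potential $\sigma$ on $D$ and $\beta>0$, let $\sigma^\beta$ solve $\omega_{\sigma^\beta}^{n-1}=e^{\beta(\sigma^\beta-\sigma)}\omega_D^{n-1}$, and set
\[
K^\beta(\sigma)=\beta\big(I(\sigma^\beta)-I(\sigma)\big)-\cJ_{\Ric(\omega_D)}(\sigma).
\]

\begin{theorem}[{\cite[\S\S3--4]{DZ}}]\label{thm:DZ}
If the K energy of $D$ is proper, then $K^{\beta_0}\ge\delta_0J-C$ for some $\beta_0,\delta_0>0$.
\end{theorem}

\paragraph{Cone metrics.}
Write $\ddc t=\theta-[D]$ with $\theta$ smooth, and put $\chi_\e=\Ric(\omega)-(1-\e)\theta$. Its average is $\bar S_\e=\bar S+O(\e)$. The log K energy is
\begin{equation}\label{eq:Keps}
K_\e(U)=\frac1V\int\log\Big(\frac{\omega_U^n}{e^{(1-\e)t}\omega^n}\Big)\omega_U^n-\cJ_{\chi_\e}(U).
\end{equation}

For $\e=1/m$ we regard $(X,(1-\e)D)$ as an orbifold. If $K_\e$ is proper, this orbifold carries a cscK metric in $\alpha$. This is the theorem of Chen--Cheng \cite{CC2}, in the version for cone metrics due to Zheng \cite{Zhe}; for these angles the solution is orbifold smooth by elliptic regularity. It minimizes $K_\e$, by convexity \cite{BB,BDL17}. In \S\S\ref{sec:MA}--\ref{sec:proof}, potentials on $X$ are orbifold smooth unless we say otherwise, and we use the Aubin--Yau theorems on orbifolds.

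\paragraph{The model metric.}
Put $a=2/\kappa$. Scale the Hermitian metric so that $t\ge t_0$, where $t_0\ge8$ and $\pm4a\theta\le t_0\omega$. For $\e=1/m\le1/t_0$ define functions of one variable by
\[
\lambda(t)=\frac{1-e^{-\e t}}{\e},\qquad \rho=\log\lambda,\qquad h=-\rho''=\frac{e^{-\e t}}{\lambda^2}.
\]
Then $0<\rho'\le1/\lambda$, $\rho'\le1/t$, and $\rho=\log\min(t,1/\e)+O(1)$. When no argument is shown, these functions are evaluated at $t$. The model potential is $v=-a\rho\le0$, so
\[
\omega_v=\omega-a\rho'\theta+ah\,dt\wedge d^ct\ge\tfrac12\omega,\qquad \omega_v^n\asymp he^t\omega^n .
\]
The form $\omega_{2v}$ is uniformly equivalent to $\omega_v$. From now on, constants do not depend on $\e$.

Near $D$ take coordinates $(y,z)$ with $D=\{z=0\}$, and put $z=\xi^m$. In the coordinates $(y,\xi)$, the form $\omega_v$ is uniformly equivalent to the product of a Euclidean metric and the hyperbolic metric of the unit disc. Composing with automorphisms of the disc, we get a \emph{chart} $\mathbb B\to X$ centered at any given point $x$, where $\mathbb B$ is the unit ball. In these charts, $\omega_v$ is uniformly equivalent to the Euclidean metric, and $\omega_v$ and $\rho-\rho(x)$ have uniformly bounded derivatives of all orders (cf.\ \cite{Gue,BG}). In particular $\omega_v$ has bounded curvature. A chart has multiplicity at most $Ce^{\rho(x)}$, so for $f\ge0$,
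\begin{equation}\label{eq:chart}
\int_{\mathbb B}f\le Ce^{\rho(x)}\int_{\{|\rho-\rho(x)|\le C\}}f\,\omega_v^n .
\end{equation}

\paragraph{Cut-off functions.}
For $T\ge t_0$, let $\zeta_T$ be a smooth concave function equal to $t$ for $t\le T-1$ and to $T$ for $t\ge T+1$. We take these functions to be translates of one another. The form
\[
\eta_T=\theta-\ddc\zeta_T=-\zeta_T''\,dt\wedge d^ct+(1-\zeta_T')\theta
\]
is smooth, closed, cohomologous to $D$, and supported in $\{t\ge T-1\}$. Since $\eta_T+C\omega\ge0$, its product with any $n-1$ positive forms in $\alpha$ has bounded total variation. Integration by parts gives
\begin{equation}\label{eq:ibp}
\int\zeta_T(\omega_U^n-\omega_{U'}^n)=\int(U-U')(\theta-\eta_T)\wedge\sum_{j=0}^{n-1}\omega_U^j\wedge\omega_{U'}^{n-1-j}.
\end{equation}

\begin{lemma}\label{lem:tail}
(i) We have $\int\zeta_T\,\omega_v^n=nV_Da\rho(T)+O(1)$, and $|\int\zeta_T(\omega_U^n-\omega_v^n)|\le C\|U-v\|_\infty$.\smallskip

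\noindent(ii) If $U_1,\dots,U_n$ have oscillation at most $M\ge1$ on $\{T/4\le t\le2T\}$, then
\[
\int_{\{t\ge T\}}\omega_{U_1}\wedge\dots\wedge\omega_{U_n}\le CM/T.
\]
\end{lemma}

\begin{proof}
The first formula follows by expanding $\omega_v^n$, since $\int_{t_0}^\infty\zeta_Th\,dt=\rho(T)+O(1)$. The second follows from \eqref{eq:ibp}.

For (ii) we may assume $T\ge2t_0$. The function $\zeta_T-\zeta_{T/2}$ is nonnegative, and is at least $T/4$ on $\{t\ge T\}$. Its integral against $\omega^n$ is bounded, and its $\ddc$ is $\eta_{T/2}-\eta_T$, which is supported in $\{T/4\le t\le2T\}$. Replace the factors $\omega$ by $\omega_{U_j}$ one at a time. Each replacement changes the integral by at most $CM$.
\end{proof}

\section{A Monge--Amp\`ere estimate on the cusp}\label{sec:MA}

We need a $C^0$ estimate that is uniform in $\e$ and logarithmic in the density. We start with a version of Tian's exponential estimate on shells around $D$.

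\begin{lemma}\label{lem:skoda}
There are $c_0,C>0$ with the following property. If $U$ is $\omega$-psh with $\sup U=0$, $T\ge t_0$, and $S(T)=\sup_{\{t\ge T-1\}}U$, then
\[
\int_{\{|t-T|\le1\}}e^{c_0(S(T)-U)}\,e^t\omega^n\le C .
\]
\end{lemma}

\begin{proof}
By \cite{Tian}, $\int e^{-c_0U}\omega^n\le C$. This proves the lemma for bounded $T$, and shows that $S(T)\ge-CT$.

Let $T$ be large, and let $\phi$ be a local potential of $\omega$. The function $z\mapsto(U+\phi)(y,z)$ is subharmonic. It is at most $C$ on a fixed disc, and at most $S(T)+C$ on a disc of radius $ce^{-T/2}$. By the three circles theorem,
\[
U\le(1-C/T)S(T)+C\le S(T)+C\quad\text{on }\{t\ge T-3\}.
\]
Now rescale $z$ by $e^{T/2}$. The region $\{t\ge T-3\}$ becomes a disc bundle over $D$, covered by finitely many coordinate patches of fixed size, and $e^t\omega^n$ becomes comparable to Lebesgue measure on the shell. In each patch, $U-S(T)+\phi$ is psh and bounded above. Moreover, $U-S(T)$ has supremum zero over $\{t\ge T-1\}$. Since $D$ is connected, the Harnack inequality along a chain of patches gives a uniform $L^1$ bound. Now apply \cite[Theorem 4.4.5]{Hor}.
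\end{proof}

\begin{proposition}\label{prop:MA}
Let $U$ be a K\"ahler potential with $\sup U=0$ and $\omega_U^n\le e^M\omega_v^n$, where $M\ge1$.\smallskip

\noindent(i) Let $b\in\{a,2a\}$. If $\int\zeta_T\,\omega_U^n\le nV_Db\rho(T)+M$ for all $T$, then $U\ge-b\rho-CM$ and $E(U)\le CM$.\smallskip

\noindent(ii) If $|\int\zeta_T(\omega_U^n-\omega_v^n)|\le M$ for all $T$, then $|U-v|\le CM$.
\end{proposition}

\begin{proof}
(i) Write $E=E(U)$, $\psi=U+b\rho$ and $k=\max(0,-\min\psi)$. On the support of $\eta_T$ we have $0\le S(T)-U\le-U$. Since $\eta_T\ge-C\omega$,
\[
\int(S(T)-U)\,\eta_T\wedge\Sigma_{n-1}(U)\ge-C(1+E).
\]
Combining this with \eqref{eq:ibp} for $U'=0$, we get
\[
nV_DS(T)\ge-\int\zeta_T\,\omega_U^n-C(1+E),\qquad\text{so}\qquad S(T)+b\rho(T)\ge-C(M+E).
\]
Sum Lemma \ref{lem:skoda} over shells and use \eqref{eq:chart}, noting that $\int_T^\infty h\le e^{-\rho(T)}$. In every chart we obtain
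\begin{equation}\label{eq:sublevel}
|\{\psi<-C(M+E)-r\}|\le Ce^{-c_0r},\qquad r\ge0.
\end{equation}

We now use B{\l}ocki's argument \cite{Blo} in the chart centered at a minimum point of $\psi$, with coordinate $x\in\mathbb B$. Choose $c>0$ with $c\,\ddc|x|^2\le\omega_{-b\rho}$, and put $\tilde\psi=\psi+c|x|^2$. Then $\ddc\tilde\psi\le\omega_U$. Let $P$ be the set where $\tilde\psi$ has a supporting hyperplane of slope less than $c/2$. On $P$ we have $\psi\le\min\psi+c$ and $\det D^2\tilde\psi\le C(\det\tilde\psi_{i\bar j})^2\le Ce^{2M}$. The gradient image of $P$ contains a ball of radius $c/2$, so $|P|\ge C^{-1}e^{-2M}$. With \eqref{eq:sublevel}, this gives
\begin{equation}\label{eq:kE}
k\le C(M+E).
\end{equation}

It remains to bound $E$. Let $T_0=AM$ with $A$ large. We have $\log(\omega_U^n/\omega^n)\le M+t+C$. The inequality $xy\le y\log y+e^x$ and Tian's estimate give
\[
c_0\int_{\{t\le T_0\}}(-U)\omega_U^n\le C+\int_{\{t\le T_0\}}(M+t+C)\,\omega_U^n\le C(M+\log T_0).
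\]
By hypothesis, $\{t\ge T\}$ has $\omega_U^n$-mass at most $C(M+\log T)/T$. Since $-U\le k+b\rho$, the rest of $E$ is at most $C(k+\log T_0)(M+\log T_0)/T_0$. Hence $E\le C_AM+CA^{-1}(\log A)k$. For large $A$, \eqref{eq:kE} gives $k+E\le CM$.

(ii) By (i) and Lemma \ref{lem:tail}, $\psi_1=U-v+CM$ is nonnegative, and $\psi_1\le a\rho+CM$. Let $\Sigma=\sum_j\omega_U^j\wedge\omega_v^{n-1-j}$. As $E(U)\le CM$ and $v$ has bounded energy, $\int\psi_1\,\omega\wedge\Sigma\le CM$. By \eqref{eq:ibp}, $\int\psi_1(\eta_T+C\omega)\wedge\Sigma\le CM$. In particular,
\[
\int\psi_1\,(-\zeta_T'')\,dt\wedge d^ct\wedge\omega^{n-1}\le CM .
\]
For large $T$, Lemma \ref{lem:skoda} shows that $S(T)$ exceeds the corresponding average of $U$ by at most $C$. Thus $S(T)+a\rho(T)\le CM$. For bounded $T$ this is clear.
\end{proof}

\section{Aubin--Yau deformations and the volume ratio}\label{sec:AY}

Assume the hypotheses of Theorem \ref{thm:analytic}. For large $m$, let $\omega_u$ be the orbifold cscK metric with $\e=1/m$, normalized by $\sup u=0$. Put
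\[
\varphi=u-v,\qquad R=2+\|\varphi\|_\infty,\qquad F=\log\frac{\omega_u^n}{\omega_v^n},\qquad
G=\log\frac{\omega_u^n}{e^{(1-\e)t}\omega^n}=F-2\rho+O(1).
\]
Our goal is to bound $R$. The cscK equation takes the two forms
\begin{equation}\label{eq:csck}
\Delta_uF=\tr_{\omega_u}\Ric(\omega_v)-\bar S_\e,\qquad
\ddc G\wedge\omega_u^{n-1}=\Big(\chi_\e-\frac{\bar S_\e}n\omega_u\Big)\wedge\omega_u^{n-1}.
\end{equation}
Let $\mu$ be a product of $n$ forms, each equal to $\omega$ or $\omega_u$. Lemma \ref{lem:tail} gives
\begin{equation}\label{eq:tails}
\int\log t\,d\mu\le C\log R,\qquad \int_{\{t\ge T\}}(R+\log t)\,d\mu\le\frac{CR(R+\log T)}T .
\end{equation}
In particular $E(u)\le CR$.

Fix $B$ with $\pm\Ric(\omega_v)\le(B-1)\omega_v$. For $\beta\ge B$, let $w_\beta$ solve the Aubin--Yau equation
\[
\omega_{w_\beta}^n=e^{F_\beta}\omega_v^n,\qquad F_\beta=\beta(w_\beta-u)-B\varphi .
\]

\begin{lemma}\label{lem:AY}
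With constants independent of $\beta$, we have
\[
|w_\beta-v|\le2R,\qquad \omega_{w_\beta}^n\le(1+C_0/\beta)\,\omega_u^n,\qquad \omega_v\le(\beta+C)e^{CR}\omega_{w_\beta}.
\]
\end{lemma}

\begin{proof}
Write $w=w_\beta$. The first bound follows by evaluating the equation at the extrema of $w-v$.

By \eqref{eq:csck}, $\Delta_u(F-F_\beta)\le C-\beta(\tr_{\omega_u}\omega_w-n)$. At a minimum point of $F-F_\beta$ we thus have $\tr_{\omega_u}\omega_w\le n+C/\beta$. The arithmetic--geometric mean inequality gives $e^{F_\beta-F}\le1+C_0/\beta$ at that point, and hence everywhere.

Finally, $\Ric(\omega_w)\ge-\beta\omega_w-2B\omega_v$. The Chern--Lu inequality gives
\[
\Delta_w\big(\log\tr_{\omega_w}\omega_v-C(w-v)\big)\ge\tr_{\omega_w}\omega_v-\beta-C,
\]
and the maximum principle gives the third bound.
\end{proof}

The measures $\omega_{w_\beta}^n$ and $\omega_u^n$ have equal mass, so the second bound makes them close in total variation. This is the key to the next result.

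\begin{proposition}\label{prop:F}
We have $|F|\le CR$.
\end{proposition}

\begin{proof}
By \eqref{eq:csck}, $\Delta_u(F+B\varphi)\le C-\tr_{\omega_u}\omega_v$. So $F\ge-C$ at a minimum point of $F+B\varphi$, and $F\ge-CR$ everywhere.

For the upper bound put $\Lambda=\beta/(2C_0)$, and solve
\[
\omega_U^n=\omega_u^n+\Lambda(\omega_u^n-\omega_{w_\beta}^n),\qquad\sup U=0.
\]
The right side is positive by Lemma \ref{lem:AY}. It is at least $\frac\Lambda2\omega_u^n$ on $Z=\{F\ge F_\beta+1\}$. By Lemma \ref{lem:tail}, Proposition \ref{prop:MA}(ii) applies with $M=\sup F+C\beta R$. For $0<\gamma\le1$,
\[
\Delta_u\big(F-B\varphi+\gamma(U-v)\big)\ge-C+n\gamma(\omega_U^n/\omega_u^n)^{1/n}.
\]
The right side is positive on $Z$ if $\gamma=C_1\Lambda^{-1/n}$ with $C_1$ large. So the maximum is attained outside $Z$, where $F\le F_\beta+1\le C\beta R$. We obtain
\[
\sup F\le C\beta R+C\beta^{-1/n}(\sup F+\beta R).
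\]
A large fixed $\beta$ gives the result.
\end{proof}

In \S\S\ref{sec:AY}--\ref{sec:slices} we now suppose, for a contradiction, that $R\to\infty$ along a sequence $\e\to0$. The symbol $o(R)$ refers to this sequence and is uniform in all other variables. Note that $\e R=o(R)$ and $\e\rho\le C$.

\begin{corollary}\label{cor:w}
The potential $w=w_R$ satisfies $|w-u|\le C$ and $\omega_w\le e^{CR}\omega_v$.
\end{corollary}

\begin{proof}
We have $F_R\le F+C\le CR$, which bounds $w-u$ from above. At a minimum point of $w-u$ we have $F_R\ge F\ge-CR$, which bounds it from below. The last assertion follows from $F_R\le CR$ and the third bound of Lemma \ref{lem:AY}.
\end{proof}

The next lemma is the only place, apart from the existence of $u$, where stability of the pair is used.

\begin{lemma}\label{lem:small}
We have $E(u)=o(R)$ and $\int|G|\,(\omega+\omega_u)\wedge\omega_u^{n-1}=o(R)$.
\end{lemma}

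\begin{proof}
First, $K_\e(u)\le K_\e(v)\le C$. Let $T=R^2$, and let $\tilde u\in\cE^1$ solve
\[
\omega_{\tilde u}^n=1_{\{t\le T\}}\omega_u^n+c\,\omega^n,\qquad\sup\tilde u=0,
\]
where $c\le C/R$ restores the total mass. By \eqref{eq:tails},
\[
\cI(u,\tilde u)\le\int_{\{t>T\}}(-u)\omega_u^n+c\int(-\tilde u)\omega^n\le C .
\]
So by \eqref{eq:holder}, $J$ and $\cJ_{\chi_\e}$ change by $o(R)$ when $u$ is replaced by $\tilde u$.

Fix a small $\e_0>0$. The entropy term of $VK_{\e_0}(\tilde u)$ is at most
\[
\int_{\{t\le T\}}(G+\e_0t)\,\omega_u^n+C\le\int G\,\omega_u^n+C\e_0R+o(R),
\]
by Lemma \ref{lem:tail}(i) and \eqref{eq:tails}. Also $|\cJ_{\chi_{\e_0}}(\tilde u)-\cJ_{\chi_\e}(\tilde u)|\le C\e_0R$. Hypothesis (i) of Theorem \ref{thm:analytic} now gives
\[
\delta J(\tilde u)-C_{\e_0}\le K_\e(u)+C\e_0R+o(R).
\]
As $\e_0$ is arbitrary, $E(u)=o(R)$.

Next, $\int G\omega_u^n\le C(1+E(u))$. The negative part $G_-$ satisfies $\int G_-\omega_u^n\le C\log R$, because $F_-e^F\le1$. Hence $\int|G|\omega_u^n=o(R)$. By \eqref{eq:csck},
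\[
\int G\,\omega\wedge\omega_u^{n-1}=\int G\,\omega_u^n-\int u\Big(\chi_\e-\frac{\bar S_\e}n\omega_u\Big)\wedge\omega_u^{n-1}=o(R).
\]

It remains to bound $G_-$ against $\omega\wedge\omega_u^{n-1}$. Fix $\beta\ge\max(B,C_0)$. Lemma \ref{lem:AY} gives $\omega_{w_\beta}^n\le2\omega_u^n$. Since $u\le0$, it also gives $G\ge\beta w_\beta-C\rho-C$. By Jensen's inequality,
\[
0\le\int F_\beta\,\omega_{w_\beta}^n\le\beta V\sup w_\beta+CE(u),
\]
so $\sup w_\beta\ge-o(R)$. Finally, $J(w_\beta)\le CR$ and $E(u)=o(R)$. So \eqref{eq:holder} gives $\int(\sup w_\beta-w_\beta)\,\omega\wedge\omega_u^{n-1}=o(R)$, which finishes the proof.
\end{proof}

\section{An averaged Schwarz lemma}\label{sec:schwarz}

In this section pointwise norms are taken with respect to $\omega_u$.

\paragraph{The Green function of $D$.}
Put $f=nV_D/V$ and solve $\Delta_ug=f-\tr_{\omega_u}\theta$. Let
\[
\tau=t+g,\qquad \Theta=\theta+\ddc g,\qquad q=|\partial\tau|^2 .
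\]
Then $\ddc\tau=\Theta-[D]$, and $\Delta_u\tau=f$ off $D$. The closed forms $\Theta$ and $\Ric(\omega_u)$ have constant trace, so their $L^2$ norms are cohomological:
\begin{equation}\label{eq:L2}
\int\big(|\Theta|^2+|\Ric(\omega_u)|^2\big)\omega_u^n\le C .
\end{equation}

\begin{lemma}\label{lem:g}
The additive constant in $g$ can be chosen so that $\tau\ge1$ and $|g|\le C(R+\rho)$. Moreover,
\[
\int dg\wedge d^cg\wedge\omega\wedge\omega_u^{n-2}\le CR .
\]
\end{lemma}

\begin{proof}
Normalize $g$ to have median zero for $\omega_u^n$, and fix a sign. Solve $\omega_U^n=\Phi\omega_u^n$ with $\sup U=0$, where $\Phi$ is smooth, $0<\Phi\le2$, and $\Phi\ge3/2$ on $\{\pm g\ge1\}$. By Proposition \ref{prop:F} and Proposition \ref{prop:MA}(i), $U\ge-2a\rho-CR$. For $0\le\gamma\le1$ and a fixed large $C_1$,
\[
\Delta_u\big(\pm g+\Lambda U-(\Lambda+C_1)u-\gamma t\big)\ge n\Lambda(\Phi^{1/n}-1)-C .
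\]
For a fixed large $\Lambda$, the maximum is therefore attained where $\pm g<1$. Thus
\[
\pm g\le\gamma t+C(R+\rho)+\sup_X(C\rho-\gamma t).
\]
At a point $x$, take $\gamma=1/t(x)$ if $t(x)\le1/\e$, and $\gamma=0$ otherwise. This gives $|g|\le C(R+\rho)$. Adding $CR$ to $g$ makes $\tau\ge1$.

Let $\mathcal D_u$ and $\mathcal D_v$ be the integrals of $dg\wedge d^cg\wedge\omega_u^{n-2}$ against $\omega_u$ and $\omega_v$. By \eqref{eq:tails}, $\mathcal D_u=\int g(\theta-\Theta)\wedge\omega_u^{n-1}\le CR$. Integrating by parts,
\[
\mathcal D_v-\mathcal D_u=\int\varphi\,(\ddc g)^2\wedge\omega_u^{n-2}
=\int\varphi(\Theta^2-\theta^2)\wedge\omega_u^{n-2}+2\int d\varphi\wedge d^cg\wedge\theta\wedge\omega_u^{n-2}.
\]
The first term is at most $CR$, by \eqref{eq:L2}. Since $\int d\varphi\wedge d^c\varphi\wedge\omega_v\wedge\omega_u^{n-2}\le CR$, the second is at most $C\sqrt{R\mathcal D_v}$. Hence $\mathcal D_v\le CR$.
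\end{proof}

\paragraph{Fluxes.}
Let $\psi$ be a compactly supported function of one variable, with primitive $\tilde\psi$ vanishing near $-\infty$. For a closed $(1,1)$-form $\Psi$, Stokes' theorem gives
\begin{equation}\label{eq:flux}
\begin{aligned}
\mathcal F_\psi(\Psi)&:=\int\psi(\tau)\,d\tau\wedge d^c\tau\wedge\Psi\wedge\omega_u^{n-2}\\
&=\big(D\cdot[\Psi]\cdot\alpha^{n-2}\big)\int_{\mathbb R}\psi-\int\tilde\psi(\tau)\,\Theta\wedge\Psi\wedge\omega_u^{n-2}.
\end{aligned}
\end{equation}
By \eqref{eq:L2}, $|\mathcal F_\psi(\Psi)|\le C\|\psi\|_{L^1}$ when $\Psi$ is $\omega_u$, $\Theta$ or $\Ric(\omega_u)$. If $\psi$ is supported in $[T,\infty)$ and $T\ge R^4/2$, then Lemma \ref{lem:tail}(ii) gives
\begin{equation}\label{eq:flux0}
\int\psi(\tau)\,q\,\omega_u^n=n\mathcal F_\psi(\omega_u)=nV_D\int_{\mathbb R}\psi+O(R/T)\|\psi\|_{L^1}.
\end{equation}
Write $\Psi(\tau,\tau)$ for the inner product of $\Psi$ with $d\tau\wedge d^c\tau$. We have the pointwise identity
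\begin{equation}\label{eq:split}
\Psi(\tau,\tau)\,\omega_u^n=(\tr_{\omega_u}\Psi)\,q\,\omega_u^n-n(n-1)\,d\tau\wedge d^c\tau\wedge\Psi\wedge\omega_u^{n-2}.
\end{equation}
For $\Psi=\Ric(\omega_u)$, it expresses the normal Ricci curvature through the scalar curvature and a flux.

\paragraph{The Bochner formula.}
For the rest of this section, $h$ and $\chi$ are evaluated at $\tau$ in integrals over $X$. We put $p=-h'/h=\e+2\rho'$, so that $p'=-2h$, and $p\le3$ on $[1,\infty)$.

\begin{lemma}\label{lem:bochner}
Let $\chi\ge0$ be a smooth function on $[1,\infty)$ that is eventually constant. Then
\[
\int(2h\chi-\chi'')\,h\,q^2\,\omega_u^n\le-\int h\chi\,\Ric(\omega_u)(\tau,\tau)\,\omega_u^n+C\int_1^\infty h\,(p\chi+|\chi'|).
\]
\end{lemma}

\begin{proof}
Suppose first that $\chi$ has compact support, and put $\phi=h\chi$. We omit the measure $\omega_u^n$. As $\Delta_u\tau$ is constant,
\[
\Delta_uq=|\tau_{ij}|^2+|\Theta|^2+\Ric(\omega_u)(\tau,\tau).
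\]
Let $\mathcal B=\operatorname{Re}(\tau_{ij}\tau_{\bar i}\tau_{\bar j})$, in a unitary frame. Then $|\tau_{ij}|^2\ge2p\mathcal B-p^2q^2$ and $\operatorname{Re}\langle\partial q,\partial\tau\rangle=\mathcal B+\Theta(\tau,\tau)$. Integration by parts gives
\[
\int\phi\,\Delta_uq=\int(\phi''q^2+f\phi'q),\qquad
\int\phi p\,\mathcal B=-\int(\phi p)'q^2-\int\phi p\,\big(fq+\Theta(\tau,\tau)\big).
\]
Combining these,
\[
\int\big(-\phi''-2(\phi p)'-p^2\phi\big)q^2\le-\int\phi\,\Ric(\omega_u)(\tau,\tau)+f\int\phi'q+2\int\phi p\big(fq+\Theta(\tau,\tau)\big).
\]
Since $p'=-2h$, the bracket on the left equals $h(2h\chi-\chi'')$. The last two terms are bounded as claimed, by \eqref{eq:flux} and \eqref{eq:split}.

In general, cut $\chi$ off between $r$ and $2r$. For fixed $\e$ the function $hq$ is bounded, and $\int_{\{r\le\tau\le2r\}}q\le Cr$. So the extra terms tend to zero as $r\to\infty$.
\end{proof}

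The pointwise Schwarz lemma would say that $hq$ is bounded. The next result says this on average over each level set.

\begin{proposition}\label{prop:schwarz}
For every smooth $\psi\ge0$ with compact support in $(0,\infty)$,
\[
\int\psi(\tau)\,h\,q^2\,\omega_u^n\le C\int_{\mathbb R}\psi .
\]
\end{proposition}

\begin{proof}
Put $\chi_T(x)=\lambda(T)^{-1}\int_0^{\min(x,T)}\lambda$. Since $\lambda'\le1$, we have $2\int_0^x\lambda\ge\lambda(x)^2$. Thus $2h\chi_T-\chi_T''$ dominates the Dirac mass at $T$. Moreover,
\[
\int_0^\infty h\chi_T=\int_0^\infty\rho'\chi_T'=1,\qquad\int_1^\infty h\chi_T'\le C.
\]
Apply Lemma \ref{lem:bochner} to $\chi=\int\psi(T)\chi_T\,dT$, and bound the Ricci term by \eqref{eq:flux} and \eqref{eq:split}.
\end{proof}

We also need the sharp constant. It gives a lower bound for the volume of the cusp.

\begin{proposition}\label{prop:volume}
For all $T\ge t_0$, we have $\int\zeta_T(t)\,\omega_u^n\ge nV_Da\rho(T)-C\log R$.
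\end{proposition}

\begin{proof}
\emph{Step 1.} Let $R^4/2\le T\le1/\e$. Let $\psi$ be supported in $[T,4T]$, with $0\le\psi\le C/T$ and $|\psi'|\le C/T^2$. We claim that
\begin{equation}\label{eq:ricci}
-\int\psi(\tau)\Ric(\omega_u)(\tau,\tau)\,\omega_u^n=nV_D\kappa\int_{\mathbb R}\psi+O\big(\e+RT^{-1/2}\big).
\end{equation}

Let $\Psi$ be $\omega$ or $\chi_\e$, and write $d^c\tau=d^ct+d^cg$ in $\mathcal F_\psi(\Psi)$. By Stokes' theorem and Lemma \ref{lem:tail}(ii), the part containing $d^ct$ is $(D\cdot[\Psi]\cdot\alpha^{n-2})\int\psi+O(R/T)$. By Cauchy--Schwarz and Lemma \ref{lem:g}, the part containing $d^cg$ is at most $C\mathcal F_\psi(\omega)^{1/2}(R/T)^{1/2}$ in absolute value. Taking $\Psi=\omega$ shows that $\mathcal F_\psi(\omega)\le C$. Taking $\Psi=\chi_\e$ and using adjunction,
\[
(n-1)\mathcal F_\psi(\chi_\e)=V_D\bar S_D\int_{\mathbb R}\psi+O\big(\e+(R/T)^{1/2}\big).
\]

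Next, $\Ric(\omega_u)=\chi_\e-\ddc G$. By \eqref{eq:flux}, for any constant $c$,
\[
\mathcal F_\psi(\ddc G)=-\int(G-c)\big(\psi'(\tau)\,d\tau\wedge d^c\tau+\psi(\tau)\Theta\big)\wedge\Theta\wedge\omega_u^{n-2}.
\]
On $\{T\le\tau\le4T\}$, the oscillation of $G$ is at most $CR$ by Proposition \ref{prop:F}. The integral of $q^2$ over this set is at most $CT^3$, by Proposition \ref{prop:schwarz}. With \eqref{eq:L2}, we get $|\mathcal F_\psi(\ddc G)|\le CRT^{-1/2}$. Now \eqref{eq:ricci} follows from \eqref{eq:split} and \eqref{eq:flux0}.\smallskip

\emph{Step 2.} Put $T_1=R^4$. The proposition is trivial if $\min(T,1/\e)\le T_1$. The left side increases with $T$, and $\rho\le\rho(1/\e)+1$. So we may assume $T_1\le T\le1/\e$. Let $\chi=\zeta_T-\zeta_{T_1}$ and
\[
N=\int_1^\infty h\chi=\rho(T)-\rho(T_1)+O(1).
\]
By a dyadic partition of unity, $h\chi$ is a sum of functions as in Step 1, plus a remainder with bounded integral. The errors in \eqref{eq:ricci} add up to at most $C+C\e\log(1/\e)\le C$.

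We have $-\chi''\ge\zeta_{T_1}''$, and the contribution of this term to Lemma \ref{lem:bochner} is bounded by Proposition \ref{prop:schwarz}. Since $\kappa=2/a$, that lemma gives
\[
\int\chi h^2q^2\,\omega_u^n\le nV_DN/a+C .
\]
By \eqref{eq:flux0}, $\int\chi hq\,\omega_u^n=nV_DN+O(1)$. Cauchy--Schwarz now yields $\int\chi(\tau)\omega_u^n\ge nV_DaN-C$. Replacing $\chi(\tau)$ by $\chi(t)$ costs at most $\int_{\{t\ge T_1/2\}}|g|\,\omega_u^n\le C$, by \eqref{eq:tails}. This finishes the proof.
\end{proof}

\section{Slices and the $K^\beta$ energy of the divisor}\label{sec:slices}

Fix $T\ge R^4$. Let $\mathcal A=\{|t-T|\le3\sqrt T\}$, and let $\pi$ be a smooth retraction of a neighborhood of $D$ onto $D$. Call a smooth K\"ahler potential $\sigma$ on $D$ \emph{admissible} if
\[
|\sigma|\le CR,\qquad\omega_\sigma\le e^{CR}\omega_D .
\]
Such a $\sigma$ has Lipschitz constant at most $e^{CR}$. By the maximum principle and the Chern--Lu inequality, as in Lemma \ref{lem:AY}, $\sigma^{\beta_0}$ is admissible as well, with a larger constant $C$.

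\begin{lemma}\label{lem:slice}
There is an admissible $\sigma=\sigma_T$ with $|\varphi-\sigma\circ\pi|\le C$ on $\mathcal A$.
\end{lemma}

\begin{proof}
Take $w$ from Corollary \ref{cor:w}. Cover $D$ by finitely many coordinate patches $(y,z)$, with local potentials $\phi_i$ for $\omega$. Fix $y$, and view
\[
b=w(y,z)+\phi_i(y,z)-\phi_i(y,0)
\]
as a subharmonic function on the flat cylinder with axial coordinate $x=-\log|z|^2$.

The oscillation of $b$ on $T/4\le x\le2T$ is at most $CR$, and its circular means are convex in $x$. So on $T/2\le x\le3T/2$ the means have slope $O(R/T)$, and the Riesz measure of $b$ has mass $O(R/T)$. Its density is at most $e^{CR}$. The difference between $b$ and its circular mean is the potential of this measure, for a kernel with a logarithmic pole and exponential decay, plus a harmonic term of size $O(Re^{-T/8})$. Hence the oscillation of $b$ on $|x-T|\le4\sqrt T$ is at most
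\[
C\frac RT\big(\sqrt T+\log(Te^{CR})\big)\le\frac CR .
\]

Let $w_i(y)$ be the mean of $w(y,\cdot)$ over the circle $x=T$. Then $|w-w_i|\le C/R$ on the part of $\mathcal A$ in the patch, and
\[
-(1+Ce^{-T/2})\omega_D\le\ddc w_i\le e^{CR}\omega_D .
\]
So $w_i$ is Lipschitz with constant $e^{CR}$, after shrinking the patches. The projections of different patches differ by $O(e^{-T/2})$ on $\mathcal A$. Hence $|w_i-w_j|\le C/R$ on overlaps.

Add cut-off functions of size $C/R$ to the $w_i$, and take a regularized maximum of width comparable to $1/R$. This gives a smooth $\hat w$ on $D$ with $-(1+C/R)\omega_D\le\ddc\hat w\le e^{CR}\omega_D$ and $|\hat w-w_i|\le C/R$. Put $\sigma=(1-C'/R)(\hat w+a\rho(T))$ with $C'$ large. Since $|w-u|\le C$, this has the required properties.
\end{proof}

\begin{lemma}\label{lem:extend}
For every admissible $\sigma$ there is a smooth $\omega$-psh function $W$ on $X$ with $|W|\le CR$, such that
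\[
|W-\sigma\circ\pi|\le C,\qquad\omega_W\le e^{CR}\omega\qquad\text{on }\{t\ge3T/4\}.
\]
\end{lemma}

\begin{proof}
The local functions $\sigma(y)+\phi_i(y,0)-\phi_i(y,z)$ are $\omega$-psh. On $\{t\ge T/4\}$ they differ from each other by at most $e^{CR-T/8}$. Glue them as in the previous proof, and multiply by $1-C/R$. Then take the regularized maximum with $-C'R(t-T/2)/T$, for a large $C'$. This last function is $\omega$-psh. It dominates near $t=T/4$, and it is dominated on $\{t\ge3T/4\}$.
\end{proof}

We now derive the identity announced in the introduction, in the form of an inequality.

\begin{proposition}\label{prop:slice}
The potential $\sigma=\sigma_T$ satisfies
\[
K^{\beta_0}(\sigma)\le\kappa I(\sigma)+o(R),\qquad
\int\zeta_T\,\omega_u^n\le nV_D\big(a\rho(T)-I(\sigma)\big)+o(R).
\]
\end{proposition}

\begin{proof}
Let $\zeta=T^{-1/2}\int_T^{T+\sqrt T}\zeta_{T'}\,dT'\ge\zeta_T$ and $\eta=\theta-\ddc\zeta(t)$. Define
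\[
I_\eta(U)=\frac1{nV_D}\int U\,\eta\wedge\Sigma_{n-1}(U),\qquad
P_\eta(U)=\frac1{V_D}\int U\,\eta\wedge\chi_\e\wedge\Sigma_{n-2}(U).
\]
Put $\sigma'=\sigma^{\beta_0}$, and let $W,W'$ be the extensions of $\sigma,\sigma'$ given by Lemma \ref{lem:extend}. Put $H=\beta_0(W'-W)$. By Lemma \ref{lem:tail}(ii), the estimates \eqref{eq:tails} also hold for products involving $\omega_W$ and $\omega_{W'}$.\smallskip

\emph{Step 1. The identity.} Integrating by parts and using $E(u)=o(R)$,
\begin{equation}\label{eq:energies}
\int\zeta\,\omega_u^n=-nV_DI_\eta(u)+o(R),\qquad
\int\zeta\,\chi_\e\wedge\omega_u^{n-1}=-V_DP_\eta(u)+o(R).
\end{equation}
Multiply the second equation in \eqref{eq:csck} by $\zeta$ and integrate. By Lemma \ref{lem:small}, $\int G\,\theta\wedge\omega_u^{n-1}=o(R)$. So
\begin{equation}\label{eq:identity}
\frac1{V_D}\int G\,\eta\wedge\omega_u^{n-1}=P_\eta(u)-\bar S_\e I_\eta(u)+o(R).
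\end{equation}

\emph{Step 2. Passing to $D$.} Consider the three quantities $I_\eta(U)$, $P_\eta(U)$ and $\int H\eta\wedge\omega_U^{n-1}$. We claim that each changes by $O(1)$ when $U=u+a\rho(T)$ is replaced by $U=W$.

After integration by parts, each difference is an integral of $u+a\rho(T)-W$ against $\eta$ and $n-1$ further forms. These forms are bounded by multiples of $\omega+\omega_u+\omega_W+\omega_{W'}$. The part $-\zeta''dt\wedge d^ct$ of $\eta$ contributes a measure of bounded mass on $\mathcal A$, where $|u+a\rho(T)-W|\le C$. The part $(1-\zeta')\theta$ is supported in $\{t\ge T-1\}$, and contributes $O(1)$ by \eqref{eq:tails}. This proves the claim.

For $U=W$ we can next replace $\eta$ by $[D]$. Indeed, $\eta-[D]=\ddc(t-\zeta)$, so the error is at most $e^{CR}\int_{\{t\ge T-1\}}t\,\omega^n\le C$. Finally, $W|_D=\sigma+O(1)$ and $W'|_D=\sigma'+O(1)$, and $\chi_\e|_D-\Ric(\omega_D)-\e\theta|_D$ is $\ddc$ of a fixed smooth function. We obtain
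\begin{align}
I_\eta(u)&=I(\sigma)-a\rho(T)+O(1),\label{eq:Ieta}\\
P_\eta(u)&=\cJ_{\Ric(\omega_D)}(\sigma)+\bar S_D\big(I(\sigma)-a\rho(T)\big)+o(R),\label{eq:Peta}\\
\frac1{V_D}\int H\eta\wedge\omega_u^{n-1}&\ge\beta_0\big(I(\sigma')-I(\sigma)\big)-C.\label{eq:Heta}
\end{align}
The last line uses the concavity of $I$. The second assertion of the proposition follows from \eqref{eq:energies} and \eqref{eq:Ieta}.\smallskip

\emph{Step 3. Passing to the level sets of $\tau$.} Put $\xi(x)=x-\zeta(x)$ and
\[
\nu=\frac1{nV_D}\,\xi''(\tau)\,q\,\omega_u^n .
\]
This is a positive measure on $\mathcal A$, of mass $1+O(R/T)$ by \eqref{eq:flux0}. The function $\xi(t)-\xi(\tau)$ is smooth, vanishes on $\{t\le T/2\}$, and is bounded by $|g|$. For $Y=G$ or $Y=H$,
\[
\int Y\eta\wedge\omega_u^{n-1}-V_D\int Y\,d\nu=\frac fn\int Y\xi'(\tau)\,\omega_u^n+\int\big(\xi(t)-\xi(\tau)\big)\,\ddc Y\wedge\omega_u^{n-1}.
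\]
The right side is $O(1)$, by \eqref{eq:csck}, \eqref{eq:tails} and Lemma \ref{lem:g}. On $\mathcal A$ we have $G=F-2\rho(T)+O(1)$. Insert this, \eqref{eq:Ieta} and \eqref{eq:Peta} into \eqref{eq:identity}. The multiples of $\rho(T)$ cancel because $a\kappa=2$, and we get
\begin{equation}\label{eq:Fnu}
\int F\,d\nu=\cJ_{\Ric(\omega_D)}(\sigma)+\kappa I(\sigma)+o(R).
\end{equation}

\emph{Step 4. The entropy bound.} Write $\nu=h(\tau)\,q\,e^F\nu_0$, where $\nu_0=\frac1{nV_D}\xi''(\tau)h(\tau)^{-1}\omega_v^n$. On $\mathcal A$, Lemma \ref{lem:g} gives $h(t)/h(\tau)\le Ce^{C\e R}$. So $\nu_0\le Ce^{C\e R}T^{-1/2}\,1_{\mathcal A}\,e^t\omega^n$, and
\[
\int e^H d\nu_0\le Ce^{C\e R}\int_De^{\beta_0(\sigma'-\sigma)}\omega_D^{n-1}=Ce^{C\e R}V_D .
\]
By Jensen's inequality,
\[
\int\big(F+\log(h(\tau)q)\big)d\nu\ge\int H\,d\nu-o(R).
\]
Proposition \ref{prop:schwarz} gives $\int\log(h(\tau)q)\,d\nu\le\int h(\tau)q\,d\nu\le C$. With \eqref{eq:Heta} and Step 3, we conclude that
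\[
\int F\,d\nu\ge\beta_0\big(I(\sigma')-I(\sigma)\big)-o(R).
\]
Comparing with \eqref{eq:Fnu} proves the first assertion.
\end{proof}

\begin{corollary}\label{cor:deep}
We have $|\varphi|=o(R)$ on $\{t\ge R^4\}$, and $\int\zeta_{R^4}\,\omega_u^n=o(R)$.
\end{corollary}

\begin{proof}
Propositions \ref{prop:volume} and \ref{prop:slice} give $I(\sigma_T)\le o(R)$. Theorem \ref{thm:DZ} and Proposition \ref{prop:slice} give $\delta_0J(\sigma_T)\le\kappa I(\sigma_T)+o(R)$. Since $\kappa>0$ and $J\ge0$, both $|I(\sigma_T)|$ and $J(\sigma_T)$ are $o(R)$. The second assertion now follows from Proposition \ref{prop:slice} with $T=R^4$. It also follows that $|\sup\sigma_T|=o(R)$.

Fix $0<\gamma<1$, and write $\sigma=\sigma_T$. The set $Z=\{\sigma\le-\gamma R\}$ has $\omega_\sigma^{n-1}$-mass $o(1)$. So we can solve $\omega_\psi^{n-1}=\Phi\,\omega_\sigma^{n-1}$ on $D$ with $\sup\psi=0$, where $\Phi$ is smooth, $0<\Phi\le3\gamma^{1-n}$, and $\Phi\ge2\gamma^{1-n}$ on $Z$. The density of this measure is at most $e^{CR}$. Tian's estimate and B{\l}ocki's argument, as in the proof of \eqref{eq:kE}, give $\psi\ge-CR$, with $C$ independent of $\gamma$ far along the sequence.

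At a maximum point of $\gamma\psi-\sigma$ we have $\omega_\sigma\ge\gamma\omega_\psi$, so this point is not in $Z$. Hence $-\sigma\le C\gamma R$. As $\gamma$ is arbitrary, $\|\sigma_T\|_\infty=o(R)$, and Lemma \ref{lem:slice} finishes the proof.
\end{proof}

\section{Existence of the cusp metric}\label{sec:proof}

\begin{proposition}\label{prop:C0}
As $\e\to0$, the functions $\varphi$ and $F$ remain uniformly bounded.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:F}, it is enough to bound $R$. Suppose that $R\to\infty$ along a sequence. On $\{t\le R^4\}$ we have $\varphi\le a\rho\le C\log R$. With Corollary \ref{cor:deep}, this gives $\sup\varphi\le o(R)$.

By the same corollary, $Z=\{\varphi\le-R/4\}$ lies in $\{t<R^4\}$. Since $u\le\varphi$ and $E(u)=o(R)$, it has $\omega_u^n$-mass $o(1)$. Fix a small $\gamma>0$. Choose a smooth $\Phi$ with $\int\Phi\,\omega_u^n=V$ and
\[
\tfrac12\le\Phi\le3\gamma^{-n},\qquad\Phi\ge2\gamma^{-n}\text{ on }Z,\qquad\Phi=1\text{ on }\{t\ge R^4\}.
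\]
Solve $\omega_U^n=\Phi\omega_u^n$ with $\sup U=0$. For every $T$, Corollary \ref{cor:deep} gives
\[
\Big|\int\zeta_T(\omega_U^n-\omega_u^n)\Big|\le C\gamma^{-n}\int\zeta_{R^4}\,\omega_u^n=o(R).
\]
So Proposition \ref{prop:MA}(ii) gives $|U-v|\le CR$, with $C$ independent of $\gamma$ far along the sequence.

At a maximum point of $\gamma(U-v)-\varphi$ we have $\omega_u\ge\gamma\omega_U$, so this point is not in $Z$. Hence $-\varphi\le R/4+2C\gamma R\le R/2$ for small $\gamma$. This contradicts the definition of $R$.
\end{proof}

The higher order estimates are those of Chen--Cheng \cite{CC1,CC2}. We insert a weight to make them uniform along the cusp.

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Put $N=\tr_{\omega_v}\omega_u$ and $N'=\tr_{\omega_u}\omega_v$. Since $F$ is bounded, each is bounded by a constant times a power of the other. Fix $p\ge2$, let $A\ge p+1$, and put
\[
Q=\log N-A(F+B\varphi),\qquad F_1=F+\frac{AB}{A-1}\varphi .
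\]
The Aubin--Yau inequality $\Delta_u\log N\ge\Delta_vF/N-CN'$ and \eqref{eq:csck} give
\begin{equation}\label{eq:Q}
\Delta_uQ\ge\frac{\Delta_vF_1}N+(A-C)N'-CA .
\end{equation}

For $r\in\mathbb R$ let $\varpi=\exp\big(\rho-\sqrt{1+(\rho-r)^2}\,\big)$. Then $|\partial\log\varpi|_v\le C$ and $\int\varpi\,\omega_v^n\le C$. Integrate \eqref{eq:Q} against $d\mu=\varpi e^{pQ}\omega_u^n$. On the left,
\[
\int\Delta_uQ\,d\mu\le\int\Big(-\frac p2|\partial Q|_u^2+CN'\Big)d\mu .
\]
On the right, $N^{-1}d\mu=\varpi e^{(p-1)Q-(A-1)F_1}\omega_v^n$. Integrate by parts with respect to $\omega_v$ and complete the square in $\partial F_1$. Since $|\partial Q|_v^2\le N|\partial Q|_u^2$,
\[
-\int\frac{\Delta_vF_1}N\,d\mu\le\int\frac{|(p-1)\partial Q+\partial\log\varpi|_v^2}{4(A-1)N}\,d\mu\le\int\Big(\frac p2|\partial Q|_u^2+CN'\Big)d\mu .
\]
For large $A$ we get $\int N'd\mu\le C\int d\mu$. As $e^{pQ}\asymp N^p$ and $N\le C(N')^{n-1}$, it follows that $\int\varpi N^p\omega_v^n\le C_p$. By \eqref{eq:chart}, $N$ and $N'$ are bounded in $L^p$ on every chart, for every $p$.

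We now use the local estimate of \cite[\S6]{CC1}. Let a smooth cscK metric on $\mathbb B$ have a bounded potential and bounded scalar curvature. Suppose that it and its inverse are bounded in $L^p$, for some $p>3n(n-1)$. Then the metric, its inverse and all their derivatives are bounded on a smaller ball, in terms of these data.

It follows that $\omega_u$ is uniformly equivalent to $\omega_v$, and that all derivatives of $\varphi$ are bounded with respect to $\omega_v$, uniformly in $\e$. As $\e\to0$, we have $v\to-a\log t$ smoothly on compact subsets of $X\setminus D$. A subsequence of $\varphi$ converges in the same sense. The limit metric has scalar curvature $\bar S$ and inherits these bounds, so it is of Poincar\'e type.
\end{proof}

\section{From K-stability to properness}

It remains to extend the uniform YTD theorem to cone angles. The argument is that of Li \cite{Li}, with Trusiani's regularization theorem as input. We use the non-Archimedean notation of \cite{BHJ17,BBJ}.

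\begin{proposition}\label{prop:proper}
Let $(X,L)$ be a polarized manifold, let $D$ be a smooth divisor (possibly empty), and let $0<\e\le1$. Suppose that $M^{\NA}_{(1-\e)D}\ge\delta J^{\NA}$ on test configurations. Then $K_\e-\delta'J$ is bounded from below for every $0<\delta'<\delta$.
\end{proposition}

\begin{proof}
The entropy part of $M^{\NA}_{(1-\e)D}(\phi)$ is $\int A_\e\,\MA(\phi)$, where $A_\e(x)=A_X(x)-(1-\e)x(D)$ is the log discrepancy of a valuation $x$.

Let $\phi\in\cE^{1,\NA}$ have finite entropy. By \cite{Tru}, there are test configurations $\phi_j$ converging strongly to $\phi$ with $\int A_X\MA(\phi_j)\to\int A_X\MA(\phi)$. The function $x\mapsto x(D)$ is nonnegative and lower semicontinuous. Hence
\[
\limsup_j\int A_\e\MA(\phi_j)\le\int A_\e\MA(\phi).
\]
The energy terms are strongly continuous. So $M^{\NA}_{(1-\e)D}\ge\delta J^{\NA}$ holds on all of $\cE^{1,\NA}$.

Suppose that $K_\e-\delta'J$ is not bounded from below. The functional $K_\e$ is convex and lower semicontinuous on $\cE^1$, and its sublevel sets have compact intersection with closed balls \cite{BDL17}. The usual limit of geodesic segments gives a unit speed ray $\{u_r\}$ with $\sup u_r=0$ and $K_\e(u_r)\le\delta'r+C$.

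The entropy of $u_r$ relative to $\omega^n$ grows at most linearly, because $e^{(1-\e/2)t}\omega^n$ has finite mass. By \cite{Li}, the ray is maximal. It therefore corresponds to some $\phi\in\cE^{1,\NA}$ with $J^{\NA}(\phi)=1$, and the slopes of the energy terms are their non-Archimedean values at $\phi$.

Let $k$ be a piecewise linear function on the Berkovich space, and let $k_r$ be a smooth family of functions on $X$ representing it. The entropy term of $K_\e(u_r)$ is at least
\[
\frac1V\int k_r\,\omega_{u_r}^n-\log\Big(\frac1V\int e^{k_r+(1-\e)t}\omega^n\Big).
\]
The first term has slope $\int k\,\MA(\phi)$ by \cite{Li}. The logarithm has slope $\sup(k-A_\e)$ by \cite{BHJ19,BBJ}. Since the pair is klt, $A_\e$ is lower semicontinuous, and we may take the supremum over $k\le A_\e$. This shows that the slope of $K_\e(u_r)$ is at least $M^{\NA}_{(1-\e)D}(\phi)\ge\delta$, a contradiction.
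\end{proof}

\end{document}
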